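\documentclass[reqno,a4paper,12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Stable Phase Retrieval below Hopf's Bound]{Stable Phase Retrieval from Operator Measurements below Hopf's Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A construction of Hopf from 1940 shows that a vector $f\in\R^d$ can be recovered up to sign from $2d-1$ quadratic measurements $\langle A_jf,f\rangle$, and from $2d-2$ of them when $d$ is even. We show that $2d-s(d-1)$ measurements suffice in every dimension, where $s(n)$ is the number of ones in the binary expansion of $n$. The operators can be chosen positive definite, and the recovery is stable. In particular, there is a nonsingular symmetric bilinear map $\R^d\times\R^d\to\R^{2d-s(d-1)}$.

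Together with known lower bounds, this shows that for $d\geq3$ operators do better than frames exactly when $d-1$ is not a power of two, and that the minimal number of measurements is $2d-\Theta(\log d)$ for almost all $d$.

Finally, we apply the construction to the Gr\"unbaum--Hadwiger--Ramos problem for two hyperplanes. We prove that $\Delta(2^k-j,2)=3\cdot2^{k-1}-j$ whenever $1\leq j<k$, and that for almost every number of measures the Ramos conjecture fails by at least a logarithmic amount.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $d$ is a positive integer, operators on $\R^d$ are self-adjoint, and $s(n)$ denotes the number of ones in the binary expansion of $n$. The real phase retrieval problem asks to recover $f\in\R^d$, up to sign, from the magnitudes $|\langle f,g_j\rangle|$ of its coefficients with respect to a frame $\{g_j\}_{j=1}^m$. The number of measurements needed for this is known: by a theorem of Balan, Casazza and Edidin \cite{BCE}, the least possible $m$ is $2d-1$.

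In this paper, we study the same question when the rank-one operators $g_jg_j^*$ are replaced by general operators. Needell, Plan, Szczepanski and Y{\i}lmaz \cite{NPSY} recently showed that such measurements allow stable recovery in infinite dimensions, where frames do not. They also explain how positive semidefinite operators of higher rank arise from second moments in cryo-electron microscopy. We ask how many measurements operators can save in finite dimensions.

\subsection{The number of operator measurements}

Given operators $\{A_j\}_{j=1}^m$ on $\R^d$, define $\beta:\R^d\to\R^m$ by $\beta(f)=(\langle A_jf,f\rangle)_{j=1}^m$.

\begin{definition}
The system $\{A_j\}_{j=1}^m$ does \textit{phase retrieval} (PR) if $\beta(f)=\beta(h)$ implies $f=\pm h$. It does \textit{stable phase retrieval} (SPR) if there is $C>0$ such that
$$\|f-h\|\,\|f+h\|\leq C\|\beta(f)-\beta(h)\|_2,\qquad f,h\in\R^d.$$
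We write $\mm(d)$ for the least size of a system on $\R^d$ that does SPR, and $\mm_+(d)$ for the least size of such a system of positive definite operators.
\end{definition}

This is the notion of $(4,\beta)$-SPR from \cite{NPSY}. In finite dimensions it is equivalent to PR, and also to stable recovery from the signed square roots of the measurements \cite[Theorem 1.11]{NPSY}.

The number $\mm(d)$ was studied in topology long before it appeared in signal processing. A bilinear map $B$ is called \textit{nonsingular} if $B(x,y)=0$ only when $x=0$ or $y=0$. By polarization, $\mm(d)$ is the least $m$ for which there is a nonsingular \textit{symmetric} bilinear map $\R^d\times\R^d\to\R^m$. Hopf \cite{Hopf} introduced this problem in order to embed real projective spaces in Euclidean space. Multiplication of real and of complex polynomials gives his bounds
\begin{equation}\label{eq:hopf}
\mm(d)\leq 2d-1\quad(d\text{ odd}),\qquad \mm(d)\leq 2d-2\quad(d\text{ even}).
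\end{equation}

Wang and Xu \cite{WX} brought this problem into phase retrieval. Using nonembedding theorems for projective spaces, they showed in \cite[Theorem 5.1]{WX} that \eqref{eq:hopf} is sharp for $d=2^k+1$ and $d=2^k+2$, $k\geq1$, and that
\begin{equation}\label{eq:lower}
\mm(d)\geq 2d-6\log_2d-O(1).
\end{equation}
Orthogonal projections were studied in \cite{CCPW,Edidin}, and Xu \cite{Xu} found six projections on $\R^4$ that do PR. Recently, Frick \cite[Lemma 4.1]{Frick} proved that $\mm_+(d)\leq 2d-2$ for every even $d\geq4$. To our knowledge, \eqref{eq:hopf} has not been improved in any dimension. In particular, it was not known whether the logarithmic term in \eqref{eq:lower} is needed.

Without the symmetry requirement, more is known. Milgram \cite{Milgram} constructed nonsingular bilinear maps that save one dimension for each nonzero binary digit. Heinosaari, Mazzarella and Wolf \cite{HMW} used his work to obtain Hermitian measurements with a similar saving, which determine a vector in a complex space up to a unimodular scalar. These maps do not give real phase retrieval: the former are not symmetric, and the latter leave a circle of ambiguities.

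\subsection{Equipartitions by two hyperplanes}

The number $\mm_+(d)$ is related to a classical mass partition problem. Let $\Delta(m,2)$ be the least $N$ such that, for any $m$ absolutely continuous probability measures on $\R^N$, there are two affine hyperplanes that cut each measure into four equal parts. Ramos \cite{Ramos} conjectured that
\begin{equation}\label{eq:ramos}
\Delta(m,2)=\lceil 3m/2\rceil.
\end{equation}
This is true when $m$ is within one of a power of two \cite{MVZ,BFHZ}. Mani-Levitska, Vre\'cica and \v Zivaljevi\'c \cite[Theorem 39]{MVZ} proved the general upper bound
\begin{equation}\label{eq:mvz}
\Delta(m,2)\leq m+2^{\lfloor\log_2m\rfloor}.
\end{equation}
By using measurement operators as covariances of Gaussian measures, Frick \cite[Lemma 3.2]{Frick} showed that
\begin{equation}\label{eq:frick}
\mm_+(d)\leq m\quad\Longrightarrow\quad\Delta(m,2)\geq m+d.
\end{equation}
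He deduced that the value in \eqref{eq:ramos} is too small by at least one when $m\equiv2\pmod 4$ and $m\geq6$, and he determined $\Delta(2^k-2,2)$.

\subsection{Main results}

Our main result is that a saving of one measurement per nonzero binary digit is possible in real phase retrieval, even with positive definite operators.

\begin{theorem}\label{thm:main}
For every $d$ there exists a system of $2d-s(d-1)$ positive definite operators on $\R^d$ that does SPR. Thus
$$\mm(d)\leq\mm_+(d)\leq 2d-s(d-1).$$
\end{theorem}

The first improvements on \eqref{eq:hopf} are $12$ measurements in $\R^7$ and $13$ measurements in $\R^8$. For $d=2^k$ the bound is $2d-\log_2d$. Combining Theorem \ref{thm:main} with the known lower bounds, we identify the dimensions in which frames are optimal, and the order of the saving in almost all dimensions.

\begin{cor}\label{cor:order}
\begin{enumerate}
\item Let $d\geq3$. Then $\mm(d)=2d-1$ if and only if $d-1$ is a power of two. The same holds for $\mm_+(d)$.
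\item For every $\varepsilon>0$, the integers $d$ satisfying
$$\left(\tfrac12-\varepsilon\right)\log_2d\leq 2d-\mm_+(d)\leq 2d-\mm(d)\leq(6+\varepsilon)\log_2d$$
have natural density one.
\end{enumerate}
\end{cor}

Since the operators are positive definite, \eqref{eq:frick} applies to them. We obtain new infinite families of exact values of $\Delta(m,2)$, and we settle \eqref{eq:ramos} for every $m$ that is not of the form $2^a+2^b-1$ with $a>b\geq2$.

\begin{theorem}\label{thm:ramos}
\begin{enumerate}
\item If $1\leq j<k$, then $\Delta(2^k-j,2)=3\cdot2^{k-1}-j$.
\item The equality \eqref{eq:ramos} fails for every even $m$ that is not a power of two, and for every odd $m$ with $s(m+1)\geq3$.
\item For every $\varepsilon>0$, the integers $m$ satisfying
$$\Delta(m,2)\geq\tfrac32m+\left(\tfrac14-\varepsilon\right)\log_2m$$
have natural density one.
\end{enumerate}
\end{theorem}

The cases $j=1$ and $j=2$ of part (1) are due to \cite{MVZ} and \cite{Frick}, respectively.

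We now describe the proof of Theorem \ref{thm:main}. We realize $\R^d$ as a space of complex polynomials, and start with Hermitian measurements that determine $f$ up to a unimodular scalar. To determine this scalar up to sign we use about $3d/4$ further quadratic forms, far more than we can afford to measure separately. We therefore add all but at most three of them to the existing measurements, with rapidly decreasing weights. The further forms come in triples, given by the Hopf map $\C^2\to\R^3$. The main point is that once a triple nearly vanishes, three of the Hermitian measurements become redundant, and their places can be used to read the next triple.

\subsection{Outline}

In Section \ref{sec:rays}, we construct the Hermitian measurements and prove an estimate that says when some of them are redundant. In Section \ref{sec:merge}, we show how two families of forms can share the same measurements, and we prove Theorem \ref{thm:main}.

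Finally, in Section \ref{sec:consequences} we deduce Corollary \ref{cor:order} and Theorem \ref{thm:ramos}, and state some questions that remain open.

\section{Hermitian measurements along dyadic rays}\label{sec:rays}

We begin with the standard reduction to bilinear maps; see \cite{Edidin,WX}. We call a finite family of bilinear forms nonsingular if the bilinear map with these coordinates is nonsingular.

\begin{lemma}\label{lem:bilinear}
Suppose a real vector space of dimension $d$ carries a nonsingular family of $m$ symmetric bilinear forms whose span contains a positive definite form. Then $\mm_+(d)\leq m$.
\end{lemma}
\begin{proof}
Nonsingularity depends only on the span. The positive definite forms are a nonempty open subset of the span, so they contain a basis of it. After identifying the space with $\R^d$, we may therefore assume that the forms are $\langle A_jx,y\rangle$ with $A_j$ positive definite. Let $B$ be the corresponding bilinear map. By compactness there is $C>0$ such that $\|x\|\|y\|\leq C\|B(x,y)\|_2$ for all $x,y$. It remains to note that $\beta(f)-\beta(h)=B(f-h,f+h)$.
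\end{proof}

Let $\cP_n$ be the space of complex polynomials of degree at most $n$. We regard $\cP_n^2$ as a real Euclidean space, with the $\ell_2$ norm of the coefficients, and we identify $\cP_n$ with $\cP_n\times\{0\}$. For $x,z$ in a real Euclidean space, write
$$\|x\wedge z\|=\big(\|x\|^2\|z\|^2-\langle x,z\rangle^2\big)^{1/2}.$$
Every alternating bilinear form is bounded by a constant multiple of $\|x\wedge z\|$. Zeros of polynomials are always counted with multiplicity.

For a polynomial $p$, put $p^*(t)=\overline{p(\bar t)}$. For a pair of polynomials $g=(g_1,g_2)$, put
$$g\cdot p=(g_1p,\,g_2p^*).$$
This product is real-bilinear, and it vanishes only if $g=0$ or $p=0$.

For $l\geq0$ let $\zeta_l=e^{i\pi/2^l}$. Let $\sigma_0=-1$ and $\sigma_l=1$ for $l\geq1$. For an integer $j\geq1$ and pairs of polynomials $x=(x_1,x_2)$ and $z=(z_1,z_2)$, define
$$E_{l,j}(x,z)=\int_j^{j+1}\im\Big(z_1(\zeta_lr)\overline{x_1(\zeta_lr)}+\sigma_l\,z_2(\zeta_lr)\overline{x_2(\zeta_lr)}\Big)\,dr.$$
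Each $E_{l,j}$ is real-bilinear and alternating. The form $(x,y)\mapsto E_{l,j}(x,iy)$ is symmetric, and
\begin{equation}\label{eq:positive}
E_{l,j}(x,ix)=\int_j^{j+1}\big(|x_1(\zeta_lr)|^2+\sigma_l|x_2(\zeta_lr)|^2\big)\,dr.
\end{equation}
In particular, this symmetric form is positive definite when $l\geq1$.

Measurements of the modulus of a holomorphic function along lines or circles were used in \cite{Jaming,BH}. With dyadic angles they give a saving of the same type as in \cite{Milgram}. We need a version that allows an arbitrary common factor and unequal degrees. For integers $a,b\geq0$, set
$$N_0(a,b)=a+b+1,\qquad N_l(a,b)=\left\lceil\frac{\lfloor a/2^{l-1}\rfloor+\lfloor b/2^{l-1}\rfloor}{2}\right\rceil,\quad l\geq1.$$

\begin{lemma}\label{lem:rays}
Let $p\in\cP_a$ and $q\in\cP_b$ be linearly independent over $\R$, and let $g$ be a nonzero pair of polynomials. Then $E_{l,j}(g\cdot p,g\cdot q)\neq0$ for some $l\geq0$ and $1\leq j\leq N_l(a,b)$.
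\end{lemma}
\begin{proof}
We will find $l$ for which the integrand has the form $W(r)F(r)$, where $W\geq0$ has finitely many zeros and $F$ is a nonzero real polynomial with at most $N_l(a,b)$ monomials. This is enough. Indeed, by Descartes' rule of signs, $F$ then has fewer than $N_l(a,b)$ positive zeros. Hence it has no zero in one of the intervals $(j,j+1)$ with $1\leq j\leq N_l(a,b)$, and the integral over this interval is nonzero.

\textbf{Case 1.} $q/p\notin\R(t)$. Take $l=0$ and
$$F(r)=\im\big(q(-r)\overline{p(-r)}\big),\qquad W(r)=|g_1(-r)|^2+|g_2(-r)|^2.$$
The integrand equals $WF$, because $\sigma_0=-1$ and replacing $p,q$ by $p^*,q^*$ changes the sign of $F$. The degree of $F$ is at most $a+b$. If $F$ were zero, then $qp^*$ would have real coefficients, and $q/p=qp^*/(pp^*)$ would belong to $\R(t)$.

\textbf{Case 2.} $q/p\in\R(t)$. By linear independence, $q/p$ is not constant. Hence there is a largest $l\geq1$ such that $q/p\in\R(t^M)$, where $M=2^{l-1}$. Write $q/p=S(t^M)/P(t^M)$ with coprime real polynomials $P$ and $S$. Then $P(t^M)$ and $S(t^M)$ are coprime as well, so
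$$p(t)=h(t)P(t^M),\qquad q(t)=h(t)S(t^M)$$
for a nonzero complex polynomial $h$. In particular, $\deg P\leq\lfloor a/M\rfloor$ and $\deg S\leq\lfloor b/M\rfloor$. Since $\zeta_l^M=i$, the integrand equals $WF$ with
\begin{align*}
W(r)&=|(g_1h)(\zeta_lr)|^2+|(g_2h^*)(\zeta_lr)|^2,\\
F(r)&=\frac1{2i}\big(S(ir^M)P(-ir^M)-S(-ir^M)P(ir^M)\big).
\end{align*}
By maximality of $l$, the function $S/P$ is not even, so $F\neq0$. Finally, $F$ is an odd polynomial in $r^M$ of degree at most $\deg P+\deg S$. It therefore has at most $N_l(a,b)$ monomials.
\end{proof}

Fix $n\geq0$. For $0\leq k\leq n$, let $I_k$ be the set of pairs $(l,j)$ with $l\geq0$ and
$$1\leq j\leq
\begin{cases}
2(n-k)+1,&l=0,\\
n-k,&l=1,\\
\min\{\lfloor n/2\rfloor,\lceil(n-k)/2\rceil\},&l=2,\\
\lfloor n/2^{l-1}\rfloor,&l\geq3.
\end{cases}$$
Then $I_0\supseteq I_1\supseteq\dots\supseteq I_n$. The set $I_0$ contains $2n+1$ pairs with $l=0$. By Legendre's formula, the number of its pairs with $l\geq1$ is
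\begin{equation}\label{eq:legendre}
\sum_{l\geq1}\lfloor n/2^{l-1}\rfloor=2n-s(n).
\end{equation}

The next estimate shows that the forms outside $I_k$ are redundant when $p$ has enough large zeros.

\begin{prop}\label{prop:estimate}
For every $n\geq0$ there exist $\Lambda,C>0$ with the following property. Let $0\leq e,k\leq n$, $g\in\cP_e^2$ and $p,q\in\cP_{n-e}$. Suppose $p$ is nonzero and has at least $2(k-e)$ zeros in $\{|t|>\Lambda\}$. Then $x=g\cdot p$ and $z=g\cdot q$ satisfy
\begin{equation}\label{eq:estimate}
\|x\wedge z\|\leq C\max_{(l,j)\in I_k}|E_{l,j}(x,z)|.
\end{equation}
\end{prop}

Note that the condition on the zeros is empty when $k\leq e$, and in particular when $k=0$.

\begin{proof}
It suffices to treat each pair $(e,k)$ separately. Suppose that for every positive integer $\nu$ there is a counterexample $(g_\nu,p_\nu,q_\nu)$ with $\Lambda=C=\nu$. Then $g_\nu\neq0$, and $p_\nu,q_\nu$ are linearly independent over $\R$. Neither side of \eqref{eq:estimate} changes when a real multiple of $p$ is added to $q$. Moreover, both sides scale in the same way when $g$, $p$ or $q$ is multiplied by a positive number. We may therefore assume that $\|g_\nu\|=1$ and that $p_\nu,q_\nu$ are orthonormal.

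Pass to a subsequence converging to $(g,p,q)$. The left side of \eqref{eq:estimate} stays bounded along the sequence, so
\begin{equation}\label{eq:limit}
E_{l,j}(g\cdot p,g\cdot q)=0,\qquad(l,j)\in I_k.
\end{equation}
Put $b=n-e$ and $a=b-2\max\{k-e,0\}$. The polynomial $p_\nu$ has at most $a$ zeros in $\{|t|\leq\nu\}$. By Hurwitz's theorem, $\deg p\leq a$. Now $a,b\leq n$ and $a+b\leq2(n-k)$. These inequalities give $N_l(a,b)\leq\lfloor n/2^{l-1}\rfloor$ for $l\geq1$, as well as
$$N_0(a,b)\leq2(n-k)+1,\quad N_1(a,b)\leq n-k,\quad N_2(a,b)\leq\lceil(n-k)/2\rceil.$$
Thus $I_k$ contains every pair $(l,j)$ with $1\leq j\leq N_l(a,b)$. Since $g\neq0$ and $p,q$ are orthonormal, \eqref{eq:limit} contradicts Lemma \ref{lem:rays}.
\end{proof}

\section{Merging measurements}\label{sec:merge}

Our goal in this section is to remove the remaining phase ambiguity with at most three additional measurements. The following lemma allows two families of forms to occupy the same positions. We use the convention that the maximum over the empty set is zero.

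\begin{lemma}\label{lem:merge}
Let $X$ be a set of pairs of unit vectors in a real Euclidean space. Let $F_1,\dots,F_L$ be alternating bilinear forms, and let $Q_1,\dots,Q_\kappa$ be bilinear forms, where $\kappa\leq L$. Put $Q_b=0$ for $b>\kappa$, and for $\delta>0$ and $1\leq\tau\leq\kappa+1$ define
$$X_\tau(\delta)=\{(x,z)\in X:\ \|x\wedge z\|\leq\delta,\ |Q_b(x,z)|\leq\delta\text{ for all }b<\tau\}.$$
Suppose there are $C,\delta>0$ such that
\begin{enumerate}
\item $\|x\wedge z\|\leq C\max_b|F_b(x,z)|$ on $X$;
\item $\|x\wedge z\|\leq C\max_{b>\tau}|F_b(x,z)|$ on $X_\tau(\delta)$, for $1\leq\tau\leq\kappa$;
\item $X_{\kappa+1}(\delta)$ is empty.
\end{enumerate}
Then for all sufficiently small $\varepsilon>0$, the forms $F_b+\varepsilon^bQ_b$, $1\leq b\leq L$, have no common zero in $X$.
\end{lemma}
\begin{proof}
Choose $K\geq1$ such that $|F_b(x,z)|\leq K\|x\wedge z\|$ and $|Q_b(x,z)|\leq K$ for all $b$ and all unit vectors $x,z$. Let $0<\varepsilon<1$ satisfy $CK^2\varepsilon\leq\delta$. Suppose $(x,z)\in X$ is a common zero, so that
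\begin{equation}\label{eq:zero}
|F_b(x,z)|=\varepsilon^b|Q_b(x,z)|\leq K\varepsilon^b,\qquad1\leq b\leq L.
\end{equation}

First, observe that if $1\leq\tau\leq\kappa+1$ and
\begin{equation}\label{eq:induction}
\|x\wedge z\|\leq CK\varepsilon^\tau,
\end{equation}
then $(x,z)\in X_\tau(\delta)$. Indeed, $\|x\wedge z\|\leq\delta$, and for $b<\tau$ we have
$$|Q_b(x,z)|=\varepsilon^{-b}|F_b(x,z)|\leq CK^2\varepsilon^{\tau-b}\leq\delta.$$
By (1) and \eqref{eq:zero}, the inequality \eqref{eq:induction} holds for $\tau=1$. If it holds for some $\tau\leq\kappa$, then (2) applies, and together with \eqref{eq:zero} it gives \eqref{eq:induction} for $\tau+1$. By induction, $(x,z)\in X_{\kappa+1}(\delta)$, which contradicts (3).
\end{proof}

The second ingredient is the Hopf map. For $u,v\in\C$, let
$$h_1=\re(u^2-v^2),\qquad h_2=\im(u^2+v^2),\qquad h_3=2\re(uv).$$
Then $h_1+ih_2=u^2-\bar v^2$ and $h_1^2+h_2^2+h_3^2=(|u|^2+|v|^2)^2$. Therefore
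\begin{equation}\label{eq:hopfmap}
h_1=h_2=0\implies|u|=|v|,\qquad h_1=h_2=h_3=0\implies u=v=0.
\end{equation}
Thus three quadratic forms that change sign under multiplication by $i$ can control four real coordinates. Pfister and Stolz \cite{PS} obtained this ratio in their bound for the level of real projective spaces.

If $u$ and $v$ are complex-linear functionals, we call the symmetric real-bilinear forms associated with $h_1,h_2,h_3$, in this order, the \textit{Hopf triple} of $(u,v)$. Each member $Q$ of a Hopf triple is the real part of a symmetric complex-bilinear form. Hence $(x,y)\mapsto Q(x,iy)$ is again symmetric.

We first treat dimensions divisible by four, where the count is simplest.

\begin{prop}\label{prop:four}
If $d=4n+4$ with $n\geq1$, then $\mm_+(d)\leq2d-s(d-1)$.
\end{prop}
\begin{proof}
We work on $\cP_n^2$, which has real dimension $d$. Let $\Lambda$ and $C$ be given by Proposition \ref{prop:estimate}.

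\textbf{Step 1.} As our first $4n+2$ symmetric forms, we take the real and imaginary parts of the coefficients of
\begin{equation}\label{eq:block}
x_1y_2^*+y_1x_2^*\in\cP_{2n}.
\end{equation}
With $z=iy$, this polynomial equals $i(x_1z_2^*-z_1x_2^*)$. Let $X$ be the set of pairs $(x,z)$ of unit vectors for which it vanishes.

If $(x,z)\in X$, then $(x_1,x_2^*)$ and $(z_1,z_2^*)$ are proportional over $\C(t)$. Hence they are polynomial multiples of one coprime pair $(g_1,g_2^*)$. Letting $e$ be the larger of the degrees of $g_1$ and $g_2$, we obtain
\begin{equation}\label{eq:factor}
x=g\cdot p,\qquad z=g\cdot q,\qquad g\in\cP_e^2,\quad p,q\in\cP_{n-e}.
\end{equation}

\textbf{Step 2.} For $1\leq j\leq n+1$, let $w_j=i(\Lambda+j)$ and
$$u_j(x)=x_1(w_j)-x_2(w_j),\qquad v_j(x)=x_1(\bar w_j)+x_2(\bar w_j).$$
Let $\kappa=3n+3$, and let $Q_{3j-2},Q_{3j-1},Q_{3j}$ be the Hopf triple of $(u_j,v_j)$.

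Suppose $x=g\cdot p\neq0$ with $g\in\cP_e^2$, and $Q_b(x,x)=0$ for all $b\leq3k$, where $0\leq k\leq n+1$. We claim that $p$ has at least $2(k-e)$ zeros in $\{|t|>\Lambda\}$. By \eqref{eq:hopfmap}, for $j\leq k$ we have $u_j(x)=\overline{v_j(x)}=0$, that is,
$$\begin{pmatrix}g_1(w_j)&-g_2(w_j)\\ g_2^*(w_j)&g_1^*(w_j)\end{pmatrix}
\begin{pmatrix}p(w_j)\\ p^*(w_j)\end{pmatrix}=0.$$
The determinant is the value at $w_j$ of $g_1g_1^*+g_2g_2^*$. This polynomial equals $|g_1|^2+|g_2|^2$ on $\R$, so it is a nonzero real polynomial of degree at most $2e$. It therefore has at most $e$ zeros in the upper half-plane. For at least $k-e$ indices $j$ we conclude that $p(w_j)=p(\bar w_j)=0$, which proves the claim.

Taking $g=x$, $p=1$, $e=n$ and $k=n+1$, we see in particular that no nonzero $x$ satisfies $Q_b(x,x)=0$ for all $b\leq\kappa$.

\textbf{Step 3.} Let $F_1=F_2=F_3=0$. Let $F_4,\dots,F_L$ be the forms $E_{l,j}$ with $(l,j)\in I_0$, listed in the order
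$$I_0\setminus I_1,\quad I_1\setminus I_2,\quad\dots,\quad I_{n-1}\setminus I_n,\quad I_n.$$
The set $I_0\setminus I_k$ contains $2k$ pairs with $l=0$ and $k$ pairs with $l=1$. Hence all forms indexed by $I_k$ occupy positions greater than $3k+3$. In particular, $\kappa\leq L$.

We verify the assumptions of Lemma \ref{lem:merge}. Condition (1) follows from \eqref{eq:factor} and Proposition \ref{prop:estimate} with $k=0$. For the other two, note that if $(x_\nu,z_\nu)\in X_\tau(1/\nu)$ converges to $(x,z)$, then $z=\pm x$, and therefore
\begin{equation}\label{eq:diagonal}
\|x\|=1,\qquad Q_b(x,x)=0\quad\text{for all }b<\tau.
\end{equation}
For $\tau=\kappa+1$ this is impossible by Step 2. By compactness, (3) holds for all small $\delta$.

Now let $1\leq\tau\leq\kappa$ and $k=\lfloor(\tau-1)/3\rfloor\leq n$. We claim that if $\delta$ is small and $(x,z)\in X_\tau(\delta)$, then the polynomial $p$ in \eqref{eq:factor} has at least $2(k-e)$ zeros in $\{|t|>\Lambda\}$. Otherwise there is a sequence of counterexamples $x_\nu=g_\nu\cdot p_\nu$ with $\delta\to0$, all with the same $e$. We may assume $\|p_\nu\|=1$. The $g_\nu$ are then bounded, since the product is a nonsingular bilinear map. A subsequence converges to a factorization $x=g\cdot p$ satisfying \eqref{eq:diagonal}. By Step 2, $p$ has at least $2(k-e)$ zeros in the open set $\{|t|>\Lambda\}$. By Hurwitz's theorem, so does $p_\nu$ for large $\nu$ in the subsequence, a contradiction.

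Thus \eqref{eq:estimate} holds on $X_\tau(\delta)$ with this value of $k$. Since $\tau\leq3k+3$, condition (2) follows.

\textbf{Step 4.} Fix a small $\varepsilon>0$, and add to the forms of Step 1 the symmetric forms
\begin{equation}\label{eq:merged}
B_b(x,y)=F_b(x,iy)+\varepsilon^bQ_b(x,iy),\qquad1\leq b\leq L.
\end{equation}
If all these forms vanished at a pair of unit vectors $(x,y)$, then $(x,iy)\in X$ would be a common zero of the forms $F_b+\varepsilon^bQ_b$. By Lemma \ref{lem:merge}, the family is nonsingular. Since $n\geq1$, one of the $F_b$ is $E_{1,1}$. By \eqref{eq:positive}, the corresponding $B_b$ is positive definite when $\varepsilon$ is small. By \eqref{eq:legendre}, the number of forms is
$$(4n+2)+3+(2n+1)+(2n-s(n))=8n+6-s(n).$$
This equals $2d-s(d-1)$, because $s(4n+3)=s(n)+2$. Lemma \ref{lem:bilinear} completes the proof.
\end{proof}

\begin{example}
For $d=8$, the signal is a pair of complex linear polynomials, and \eqref{eq:block} gives six forms. Three more come from the first Hopf triple. The second Hopf triple is added to $E_{0,2}$, $E_{0,3}$ and $E_{1,1}$, while $E_{0,1}$ is used unchanged. This gives $13$ forms in total.
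\end{example}

In the remaining dimensions we use a single polynomial. To avoid losing a measurement to rounding, we now use both implications in \eqref{eq:hopfmap}.

\begin{prop}\label{prop:other}
If $d\geq2$ is not divisible by $4$, then $\mm_+(d)\leq2d-s(d-1)$.
\end{prop}
\begin{proof}
Write $d=2n+2-\theta$ with $\theta\in\{0,1\}$. If $\theta=0$, then $n$ is even. Let $\Lambda$ and $C$ be given by Proposition \ref{prop:estimate}, and put
$$w=i(\Lambda+n+1),\qquad U=\{t\in\C:|t-w|<n+1\}.$$
Every point of $U$ has imaginary part greater than $\Lambda$. For $x\in\cP_n$ write $x(t)=\sum_jc_j(x)(t-w)^j$, where $c_j=0$ for $j>n$. Define
$$V=\cP_n\quad\text{if }\theta=0,\qquad V=\{x\in\cP_n:\re c_0(x)=0\}\quad\text{if }\theta=1.$$
Then $V$ has real dimension $d$, and every $x\in V\cap iV$ satisfies $c_j(x)=0$ for $j<\theta$.

\textbf{Step 1.} As our first $2n+1$ symmetric forms on $V$, we take
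$$\re\big(y(j)\overline{x(j)}\big),\qquad j=0,1,\dots,2n.$$
Their sum is positive definite. With $z=iy$, they all vanish if and only if $\im(z\bar x)$ vanishes on $\R$. Let $X$ be the set of pairs of unit vectors $(x,z)\in V\times iV$ with this property. The forms $E_{0,j}$ vanish on $X$. If $(x,z)\in X$, then $z/x\in\R(t)$, and writing this quotient in lowest terms gives
\begin{equation}\label{eq:realfactor}
x=gp,\qquad z=gq,\qquad g\in\cP_e,\quad p,q\in\cP_{n-e}\cap\R[t],
\end{equation}
where $e=\deg g$.

\textbf{Step 2.} List the Hopf triples of $(c_\theta,c_{\theta+1}),(c_{\theta+2},c_{\theta+3}),\dots$ one after another. Let $Q_1,\dots,Q_\kappa$ be the first
$$\kappa=\lceil3(n+1-\theta)/2\rceil$$
forms in this list. By \eqref{eq:hopfmap}, if $x\in V\cap iV$ and $Q_b(x,x)=0$ for all $b\leq\kappa$, then $x=0$. Here we use that when $n+1-\theta$ is odd, the last pair is $(c_n,0)$, for which two forms suffice.

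For $1\leq\tau\leq\kappa$, put
$$k(\tau)=\theta+\lfloor2(\tau-1)/3\rfloor.$$
Then $k(\tau)\leq n$. We claim that if $x\in V\cap iV$ is nonzero and $Q_b(x,x)=0$ for all $b<\tau$, then $x$ has at least $k(\tau)$ zeros in $U$.

Write $\tau-1=3\mu+\rho$ with $\rho\in\{0,1,2\}$. By \eqref{eq:hopfmap}, we have $x=(t-w)^{\theta+2\mu}\tilde x$ for a nonzero polynomial $\tilde x$. This proves the claim if $\rho\leq1$. If $\rho=2$, we need one more zero, and we know in addition that $|\tilde x(w)|=|\tilde x'(w)|$. Either $\tilde x(w)=0$, or the zeros $t_j$ of $\tilde x$ satisfy
$$1=\left|\frac{\tilde x'(w)}{\tilde x(w)}\right|\leq\sum_j\frac1{|w-t_j|}.$$
In the second case $|w-t_j|\leq n$ for some $j$. In both cases $\tilde x$ has a zero in $U$, as required.

\textbf{Step 3.} Let $I_k'=\{(l,j)\in I_k:l\geq1\}$. Let $F_1,\dots,F_L$ consist of $2-\theta$ zero forms, followed by the forms $E_{l,j}$ with $(l,j)\in I_0'$, in the order $I_0'\setminus I_1',\dots,I_{n-1}'\setminus I_n',I_n'$. Counting the pairs with $l=1$ and $l=2$ gives
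$$|I_0'\setminus I_k'|\geq k+\lfloor n/2\rfloor-\lceil(n-k)/2\rceil=
\begin{cases}
\lfloor3k/2\rfloor,&n\text{ even},\\
\lfloor(3k-1)/2\rfloor,&n\text{ odd}.
\end{cases}$$
On the other hand, if $k=k(\tau)$, then $2(\tau-1)\leq3(k-\theta)+2$, and so
$$\tau\leq
\begin{cases}
2+\lfloor3k/2\rfloor,&\theta=0,\\
1+\lfloor(3k-1)/2\rfloor,&\theta=1.
\end{cases}$$
Since $n$ is even when $\theta=0$, in all cases we obtain
\begin{equation}\label{eq:positions}
\tau\leq2-\theta+|I_0'\setminus I_{k(\tau)}'|,\qquad1\leq\tau\leq\kappa.
\end{equation}
Thus $\kappa\leq L$, and all forms indexed by $I'_{k(\tau)}$ occupy positions greater than $\tau$.

We verify the assumptions of Lemma \ref{lem:merge}. Condition (1) follows from \eqref{eq:realfactor} and Proposition \ref{prop:estimate} with $k=0$, since the forms $E_{0,j}$ vanish on $X$. If $(x_\nu,z_\nu)\in X_\tau(1/\nu)$ converges to $(x,z)$, then $z=\pm x$. Hence $x\in V\cap iV$ and \eqref{eq:diagonal} holds. Step 2, compactness and Hurwitz's theorem now give two conclusions for all small $\delta$. First, $X_{\kappa+1}(\delta)$ is empty, which is (3). Second, if $\tau\leq\kappa$ and $(x,z)\in X_\tau(\delta)$, then $x$ has at least $k=k(\tau)$ zeros in $U$.

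For such a pair, consider the factorization \eqref{eq:realfactor}. At most $e$ of these zeros belong to $g$, so $p$ has at least $k-e$ zeros in $U$. As $p$ is real, it has equally many in the conjugate disc, which is disjoint from $U$. Therefore $p$ has at least $2(k-e)$ zeros in $\{|t|>\Lambda\}$. Proposition \ref{prop:estimate} and \eqref{eq:positions} give (2).

\textbf{Step 4.} As before, Lemma \ref{lem:merge} shows that for small $\varepsilon>0$ the forms of Step 1, together with the forms \eqref{eq:merged}, are a nonsingular family of symmetric forms on $V$. Its span contains a positive definite form by Step 1. By \eqref{eq:legendre}, its size is
$$(2n+1)+(2-\theta)+(2n-s(n))=4n+3-\theta-s(n).$$
This equals $2d-s(d-1)$, because $s(d-1)=s(n)+1-\theta$. We conclude by Lemma \ref{lem:bilinear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $d=1$ is trivial. For $d=4$ the claim is $\mm_+(4)\leq6$, which is known \cite[Lemma 4.1]{Frick}. All other dimensions are covered by Propositions \ref{prop:four} and \ref{prop:other}. Repeating operators if necessary, we obtain a system of the stated size.
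\end{proof}

\begin{remark}\label{rem:embedding}
Take $d=n+1$ in Theorem \ref{thm:main}. The map $[f]\mapsto\beta(f)/\sum_j\beta_j(f)$ embeds $\mathbb{RP}^n$ in an affine space of dimension $2n-s(n)+1$. Smooth embeddings in this dimension were suggested by Atiyah and are known to exist; see Steer \cite{Steer} and the account in \cite[Section 4]{Kotschick}. Theorem \ref{thm:main} shows that they can be given by ratios of quadratic forms.
\end{remark}

\section{Measurement numbers and equipartitions}\label{sec:consequences}

We use the following consequence of the law of large numbers. For every $\varepsilon>0$, all but $o(T)$ integers $0\leq n\leq T$ satisfy
\begin{equation}\label{eq:digits}
s(n)\geq\left(\tfrac12-\varepsilon\right)\log_2T.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:order}]
Let $d\geq3$. If $d-1$ is not a power of two, then $s(d-1)\geq2$, and Theorem \ref{thm:main} gives $\mm(d)\leq\mm_+(d)\leq2d-2$. If $d-1$ is a power of two, then $\mm(d)=2d-1$ by \cite[Theorem 5.1]{WX}, while $\mm_+(d)\leq2d-1$ by Theorem \ref{thm:main}. This proves (1). Part (2) follows from Theorem \ref{thm:main}, \eqref{eq:digits} and \eqref{eq:lower}.
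\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ramos}]
For (1), let $m=2^k-j$ and $d=2^{k-1}$. Since $s(d-1)=k-1\geq j$, Theorem \ref{thm:main} gives $\mm_+(d)\leq m$. By \eqref{eq:frick}, we have $\Delta(m,2)\geq m+2^{k-1}$. As $m<2^k$, the reverse inequality follows from \eqref{eq:mvz}.

For (2), let $d=\lceil m/2\rceil+1$. If $m$ is even, then $2d=m+2$ and $s(d-1)=s(m)\geq2$. If $m$ is odd, then $2d=m+3$ and $s(d-1)=s(m+1)\geq3$. In both cases $\mm_+(d)\leq m$, and hence
$$\Delta(m,2)\geq m+d=\lceil3m/2\rceil+1.$$

For (3), we may assume $\varepsilon<1/4$. Let $T$ be large and put $r=\lceil(\frac14-\varepsilon)\log_2T\rceil$. For $m\leq T$, let $d=\lfloor m/2\rfloor+r+1$. By \eqref{eq:digits}, for all but $o(T)$ of these $m$ we have
$$s(d-1)\geq\left(\tfrac12-\varepsilon\right)\log_2T\geq2r+2.$$
For such $m$, Theorem \ref{thm:main} gives $\mm_+(d)\leq2\lfloor m/2\rfloor\leq m$. Therefore $\Delta(m,2)\geq m+d\geq\frac32m+r$, which proves (3).
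\end{proof}

Theorem \ref{thm:main} is sharp for $d=2^k+1$ and $d=2^k+2$, $k\geq1$, but we have not determined $\mm(d)$ in general. The lower bounds quoted above come from nonembedding theorems, and so they do not use that the measurements are quadratic.

\begin{question}
For $d\geq3$, is $\mm(d)-1$ the least dimension of a Euclidean space in which $\mathbb{RP}^{d-1}$ embeds smoothly?
\end{question}

Next, our operators are positive definite, but the construction does not produce the projections considered in \cite{CCPW,Edidin,Xu}.

\begin{question}
Can $2d-s(d-1)$ orthogonal projections do PR on $\R^d$?
\end{question}

Finally, the stability constant in Theorem \ref{thm:main} is obtained by compactness, and we have no useful estimate of its dependence on $d$.

\begin{question}
Are there systems of at most $2d$ operators on $\R^d$, each of norm at most one, whose stability constants grow at most polynomially in $d$?
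\end{question}

\begin{thebibliography}{99}

\bibitem{BCE}
R.~Balan, P.~Casazza and D.~Edidin, \emph{On signal reconstruction without phase}, Appl. Comput. Harmon. Anal. \textbf{20} (2006), 345--356.

\bibitem{BFHZ}
P.~V.~M. Blagojevi\'c, F.~Frick, A.~Haase and G.~M. Ziegler, \emph{Hyperplane mass partitions via relative equivariant obstruction theory}, Doc. Math. \textbf{21} (2016), 735--771.

\bibitem{BH}
B.~G. Bodmann and N.~Hammen, \emph{Stable phase retrieval with low-redundancy frames}, Adv. Comput. Math. \textbf{41} (2015), 317--331.

\bibitem{CCPW}
J.~Cahill, P.~G. Casazza, J.~Peterson and L.~Woodland, \emph{Phase retrieval by projections}, Houston J. Math. \textbf{42} (2016), 537--558.

\bibitem{Edidin}
D.~Edidin, \emph{Projections and phase retrieval}, Appl. Comput. Harmon. Anal. \textbf{42} (2017), 350--359.

\bibitem{Frick}
F.~Frick, \emph{Counterexamples to the Ramos conjecture for two hyperplanes}, arXiv:2609.26723 (2026).

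\bibitem{HMW}
T.~Heinosaari, L.~Mazzarella and M.~M. Wolf, \emph{Quantum tomography under prior information}, Comm. Math. Phys. \textbf{318} (2013), 355--374.

\bibitem{Hopf}
H.~Hopf, \emph{Systeme symmetrischer Bilinearformen und euklidische Modelle der projektiven R\"aume}, Vierteljschr. Naturforsch. Ges. Z\"urich \textbf{85} (1940), Beiblatt, 165--177.

\bibitem{Jaming}
P.~Jaming, \emph{Uniqueness results in an extension of Pauli's phase retrieval problem}, Appl. Comput. Harmon. Anal. \textbf{37} (2014), 413--441.

\bibitem{Kotschick}
D.~Kotschick, \emph{Updates on Hirzebruch's 1954 problem list}, arXiv:1305.4623 (2013).

\bibitem{MVZ}
P.~Mani-Levitska, S.~Vre\'cica and R.~\v Zivaljevi\'c, \emph{Topology and combinatorics of partitions of masses by hyperplanes}, Adv. Math. \textbf{207} (2006), 266--296.

\bibitem{Milgram}
R.~J. Milgram, \emph{Immersing projective spaces}, Ann. of Math. (2) \textbf{85} (1967), 473--482.

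\bibitem{NPSY}
D.~Needell, Y.~Plan, T.~Szczepanski and \"O.~Y{\i}lmaz, \emph{Stable phase retrieval from operator measurements}, arXiv:2611.27085 (2026).

\bibitem{PS}
A.~Pfister and S.~Stolz, \emph{On the level of projective spaces}, Comment. Math. Helv. \textbf{62} (1987), 286--291.

\bibitem{Ramos}
E.~A. Ramos, \emph{Equipartition of mass distributions by hyperplanes}, Discrete Comput. Geom. \textbf{15} (1996), 147--167.

\bibitem{Steer}
B.~Steer, \emph{On the embedding of projective spaces in Euclidean space}, Proc. London Math. Soc. (3) \textbf{21} (1970), 489--501.

\bibitem{WX}
Y.~Wang and Z.~Xu, \emph{Generalized phase retrieval: measurement number, matrix recovery and beyond}, Appl. Comput. Harmon. Anal. \textbf{47} (2019), 423--446.

\bibitem{Xu}
Z.~Xu, \emph{The minimal measurement number for low-rank matrix recovery}, Appl. Comput. Harmon. Anal. \textbf{44} (2018), 497--508.

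\end{thebibliography}

\end{document}
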